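\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\le{\leqslant}
\def\ge{\geqslant}

\newcommand{\veps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
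\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}{Assumption}

\numberwithin{equation}{section}

\title[Equipartition with frozen random mixing]{Equipartition for weakly nonlinear waves with frozen random mixing: An H-theorem for a class of deterministic symplectic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that a nonlinearity of any fixed strength $\veps$ drives a large deterministic wave system to thermal equilibrium, for a class of symplectic maps in which an on-site four-wave interaction alternates with fixed Haar distributed unitary matrices. The mode intensities reach the Rayleigh--Jeans distribution on the optimal time scale $\veps^{-2}$, uniformly in the size $N$ of the system, and remain near it at most later times. For every $K$, this holds outside a set of initial data of Gibbs measure $e^{-KN}$, so that no random phase assumption is needed. The proof rests on an H-theorem for the distance between an orbit and the linear span of its past. This answers the equipartition question of Fermi, Pasta and Ulam for these systems.
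\end{abstract}

\maketitle

\section{Introduction}

Classical statistical mechanics predicts that a large system of linear oscillators reaches equipartition once a weak nonlinearity is switched on. Whether the equations of motion actually produce this behavior is the question of Fermi, Pasta, Ulam and Tsingou \cite{FPU}. It is of most interest in the thermodynamic limit, where the number $N$ of oscillators tends to infinity and the strength $\veps$ of the nonlinearity stays fixed.

Simulations point to a positive answer in many models, often on the time scale $\veps^{-2}$ of wave kinetic theory; see the review \cite{Fu}. Two kinds of models have been proposed to study the question in its simplest form. Frahm and Shepelyansky \cite{FS} take the linear part to be a random matrix, which removes the special features of a chain. Malishava and Flach \cite{MF} replace the flow by a nonlinear unitary map. Thermalization is observed numerically in both.

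The mathematical theory is much less complete. A state out of equilibrium lies in a region of phase space whose Gibbs measure is exponentially small in $N$, so statements about typical points do not apply to it. Nor can one expect ergodicity, as nearly integrable systems usually have invariant tori. One has to show that the orbits which fail to thermalize are rarer than the non-equilibrium states themselves.

We prove this here for unitary maps with a random matrix as their linear part. The simplest member of our class is
\begin{equation}\label{eq:kerr}
  \Phi:\C^N\to\C^N,\qquad \Phi(Z)=U\bigl(e^{-i\veps\abs{Z(j)}^2}Z(j)\bigr)_{j=1}^N,
\end{equation}
where $U$ is a Haar distributed unitary matrix, drawn once and used at every step. The general member has several frequency bands, coupled on each site by a nondegenerate quartic Hamiltonian, and may have several conserved quantities. Let $D$ denote the distance of the macroscopic observables from the Rayleigh--Jeans values that these quantities select. We show that, for every $K$, all initial data outside a set of Gibbs measure $e^{-KN}$ satisfy
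\[
  \frac1T\sum_{t=1}^T D(\Phi^tZ)^2\le\frac{C_K}{\veps^2}\biggl(\frac1T+\sqrt{\frac{\log N}{N}}\biggr)\qquad\text{for all }T\ge1 .
\]
The dynamics contains no noise, $\veps$ need not tend to zero, and the initial data may depend on $U$. The time scale $\veps^{-2}$ is optimal. We know of no earlier theorem of this kind for a weakly nonlinear symplectic system. Our systems are of mean field type and evolve in discrete time; the result does not cover the Fermi--Pasta--Ulam chain or the continuous time model of \cite{FS}.

The main idea is to measure entropy by the distance of the current state from the linear span of the earlier ones. A unitary matrix preserves this distance. A volume preserving map of the sites cannot decrease it, except on an exponentially rare event, and a nonlinear map increases it unless the system is in equilibrium. The logarithm of the distance therefore acts as Boltzmann's entropy. Since it is bounded above, an orbit that stays out of equilibrium must pay an exponentially small factor in probability at every step.

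We now describe the closest rigorous results. For the Fermi--Pasta--Ulam chain in the thermodynamic limit, the known estimates bound the thermalization time from below; see \cite{MBC} and the survey \cite{BCM}. Fritz, Funaki and Lebowitz \cite{FFL} and Olla, Varadhan and Yau \cite{OVY} show that stationary states of finite entropy are thermal after a conservative noise is added to the Hamiltonian dynamics. Without noise, Kapustin \cite{Kapustin} proves thermalization for a family of classical Floquet systems of algebraic origin, built from automorphisms of tori, which are not weak perturbations of linear oscillators.

A second line of work derives the wave kinetic equation. This was done for the nonlinear Schr\"odinger equation by Lukkarinen and Spohn \cite{LS} at equilibrium, and by Deng and Hani \cite{DH1,DH2} out of equilibrium, for as long as the kinetic solution exists. See \cite{VW} for the Fermi--Pasta--Ulam chain. Dubach, Germain and Harrop-Griffiths \cite{DGH} treat a Hermitian random matrix with a cubic nonlinearity, up to a fractional power of the kinetic time. In these works $\veps$ tends to zero, the initial data are specially prepared, and the time is at most a fixed multiple of $\veps^{-2}$. Our main theorem has none of these three restrictions.

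\medskip

The maps and their equilibria are introduced in Section~\ref{sec:model}. In Section~\ref{sec:rep} we represent an orbit as a stochastic process and relate this representation to earlier methods. It leads to a formal H-theorem in Section~\ref{sec:formal}. The rigorous result is stated in Section~\ref{sec:main}, along with examples. In Section~\ref{sec:kinetic} we solve \eqref{eq:kerr} for Gaussian data, which gives the kinetic equation for all times and shows that our time scale is sharp. Section~\ref{sec:proof} contains the proof of the main theorem.

\section{Nonlinear waves with frozen random mixing}\label{sec:model}

\subsection{The dynamics}

On $\C^N$ we use the normalized inner product
\[
  \ip xy=\frac1N\sum_{j=1}^N\overline{x(j)}\,y(j),\qquad\norm x^2=\ip xx .
\]
Unit vectors, orthonormal frames and distances in $\C^N$ refer to this inner product, and $P_W$ is the orthogonal projection onto a subspace $W$. The symbol $\abs{\,\cdot\,}$ denotes the usual Euclidean norm.

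Fix a number $m\ge1$ of frequency bands. A state is a point $Z=(Z_1,\dots,Z_m)\in(\C^N)^m$, with $\norm Z^2=\sum_k\norm{Z_k}^2$. Its amplitude at site $j$ is $Z(j)=(Z_1(j),\dots,Z_m(j))\in\C^m$. On each site the bands interact through a real valued Hamiltonian
\begin{equation}\label{eq:H}
  H(z)=\sum_{k_1,k_2,k_3,k_4=1}^m T_{k_1k_2k_3k_4}\,\bar z_{k_1}\bar z_{k_2}z_{k_3}z_{k_4},\qquad z\in\C^m .
\end{equation}
Let $X=-i\,\partial H/\partial\bar z$ be its vector field and $f_\veps$ the flow of $X$ at time $\veps$. The flow conserves $\abs z^2$, so it is globally defined, and it preserves Lebesgue measure. Since $X$ is cubic,
\begin{equation}\label{eq:taylor}
  f_\veps(z)=z+\veps X(z)+O(\abs z^5)\qquad\text{as }z\to0 .
\end{equation}

Let $U=(U_1,\dots,U_m)$ be independent Haar distributed $N\times N$ unitary matrices. We study the symplectic map $\Phi$ given by
\begin{equation}\label{eq:Phi}
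  F(Z)(j)=f_\veps\bigl(Z(j)\bigr),\qquad\Phi(Z)_k=U_k\,F(Z)_k .
\end{equation}
Both $F$ and $\Phi$ preserve the Gibbs measure
\[
  \gamma(\mathrm dZ)=\pi^{-mN}e^{-N\norm Z^2}\ud Z ,
\]
under which all entries $Z_k(j)$ are independent standard complex Gaussians.

Let $\chi_{k,\alpha}$ be an orthonormal eigenbasis of $U_k$, with eigenvalues $e^{i\theta_{k,\alpha}}$. The \emph{mode intensities} are $I_{k,\alpha}=N\abs{\ip{\chi_{k,\alpha}}{Z_k}}^2$. For $\veps=0$ all $mN$ of them are conserved. Their distribution over the spectrum is described by the Fourier coefficients
\begin{equation}\label{eq:modes}
  \ip{Z_k}{U_k^lZ_k}=\frac1N\sum_{\alpha=1}^NI_{k,\alpha}\,e^{il\theta_{k,\alpha}},\qquad l=0,1,2,\dots
\end{equation}
Equipartition within band $k$ means that the coefficients with $l\ge1$ are small.

\subsection{Rayleigh--Jeans equilibria}

Define the space of \emph{collision invariants}
\[
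  \cI=\Bigl\{\lambda\in\R^m:\ \sum_k\lambda_k\abs{z_k}^2\text{ is conserved by the flow of }X\Bigr\}.
\]
It contains $(1,\dots,1)$. For $\lambda\in\cI$, the quantity $\sum_k\lambda_k\norm{Z_k}^2$ is conserved by $\Phi$.

For $a\in\C^m$ and $v\in(0,\infty)^m$, write $1/v=(1/v_1,\dots,1/v_m)$ and
\begin{equation}\label{eq:gauss}
  p_{a,v}(z)=\prod_{k=1}^m\frac1{\pi v_k}\exp\Bigl(-\frac{\abs{z_k-a_k}^2}{v_k}\Bigr).
\end{equation}
If $1/s\in\cI$, the product of the densities $p_{0,s}$ over all sites is invariant under $\Phi$. Under this measure every mode of band $k$ has mean intensity $s_k$. These are the Rayleigh--Jeans equilibria.

The conserved quantities of a state select one equilibrium. Suppose that all $Z_k\ne0$, which holds along $\gamma$-almost every orbit. The set of $s\in(0,\infty)^m$ such that $s-(\norm{Z_k}^2)_k$ is orthogonal to $\cI$ is convex and bounded, and $\sum_k\log s_k$ has a unique maximizer $s=s(Z)$ on it. The maximizer is characterized by
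\begin{equation}\label{eq:s}
  s-\bigl(\norm{Z_k}^2\bigr)_{k}\perp\cI,\qquad 1/s\in\cI .
\end{equation}
In particular $\sum_ks_k=\norm Z^2$, and $s(Z)$ is constant along orbits.

Given an integer $l_0\ge1$ and a $1$-Lipschitz function $\varphi:\C^m\to\R$, we measure the distance from equilibrium by
\begin{equation}\label{eq:D}
  D(Z)^2=\sum_{k=1}^m\sum_{l=0}^{l_0}\bigl\lvert\ip{Z_k}{U_k^lZ_k}-s_k\delta_{l0}\bigr\rvert^2
  +\biggl\lvert\frac1N\sum_{j=1}^N\varphi(Z(j))-\int_{\C^m}\varphi\,p_{0,s}\ud z\biggr\rvert^2,\qquad s=s(Z).
\end{equation}
The first term tests the distribution of intensity over the bands and over the modes of each band. The second tests the distribution of amplitudes over the sites.

\section{Stochastic representation of an orbit}\label{sec:rep}

Once $U$ is drawn, the dynamics is deterministic. A short piece of an orbit, however, depends on the action of $U$ on only a few vectors. By revealing $U$ along the orbit we obtain a process which receives a new random vector at each step.

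\subsection{Revealing a Haar matrix}

Let $\zeta$ be a random element independent of $U$, which we call the \emph{seed}. Suppose that for each band $k$ we choose orthonormal vectors $w_{k,0},\dots,w_{k,n-1}$ in succession, with $n<N$, and set
\[
  \xi_{k,t+1}=U_kw_{k,t},\qquad\cF_t=\sigma\bigl(\zeta,\ \xi_{k,r}:1\le k\le m,\ 1\le r\le t\bigr).
\]
We require that $w_{k,t}$ be $\cF_t$-measurable, and write
\[
  W_{k,t}=\spn(w_{k,0},\dots,w_{k,t-1}),\qquad V_{k,t}=U_kW_{k,t}=\spn(\xi_{k,1},\dots,\xi_{k,t}).
\]

\begin{lemma}\label{lem:cond}
Conditionally on $\cF_t$, the restrictions $U_k:W_{k,t}^\perp\to V_{k,t}^\perp$ are independent Haar distributed isometries. Consequently the vectors $\xi_{k,t+1}$ are conditionally independent and uniform on the unit spheres of $V_{k,t}^\perp$. The frames $(\xi_{k,1},\dots,\xi_{k,n})$ are uniformly distributed and independent of $\zeta$.
\end{lemma}

\begin{proof}
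Let $\widetilde U:W\to V$ be a Haar isometry and $w\in W$ a fixed unit vector. Then $\widetilde Uw$ is uniform on the unit sphere of $V$. The law of $\widetilde U$ is invariant under right multiplication by the unitary maps of $W$ that fix $w$, and these act transitively on the isometries with a given value at $w$. Hence, given $\widetilde Uw$, the restriction of $\widetilde U$ to the orthogonal complement of $w$ is Haar distributed. The lemma follows by induction on $t$.
\end{proof}

We will apply the lemma to adaptively chosen input vectors which are not orthonormal. In that case $w_{k,t}$ is the normalized component of the input orthogonal to $W_{k,t}$. If this component vanishes, we use instead the first coordinate vector which is not in $W_{k,t}$.

\subsection{Predictable part and innovation}

Let the seed be an initial state $Z^0$ with law $\gamma$, and let $\PP$ be the joint law of $(U,Z^0)$. Put
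\[
  Z^t=\Phi^t(Z^0),\qquad Y^t=F(Z^t),
\]
and use $Y^0_k,Y^1_k,\dots$ as the inputs in Lemma~\ref{lem:cond}. Since $Z_k^{t}=U_kY_k^{t-1}$, we obtain for $t\ge1$
\begin{equation}\label{eq:rep}
  Z_k^t=a_{k,t}+\sqrt{v_{k,t}}\;\xi_{k,t},
\end{equation}
where
\begin{equation}\label{eq:av}
  a_{k,t}=\sum_{r=1}^{t-1}\ip{w_{k,r-1}}{Y_k^{t-1}}\,\xi_{k,r}\in V_{k,t-1},\qquad v_{k,t}=\dist\bigl(Y_k^{t-1},W_{k,t-1}\bigr)^2 .
\end{equation}
We call $a_t=(a_{k,t})_k$ the \emph{predictable part} and $v_t=(v_{k,t})_k$ the \emph{innovation variances}. By induction, $Z^t$ is $\cF_t$-measurable, while $a_t$, $v_t$ and the spaces $W_{k,t}$ are $\cF_{t-1}$-measurable. Conservation of the norm gives
\begin{equation}\label{eq:pyth}
  \norm{a_t}^2+\sum_kv_{k,t}=\norm{Z^0}^2 .
\end{equation}
The entropy of the orbit at time $t$ is defined to be
\begin{equation}\label{eq:h}
  h_t=\sum_{k=1}^m\log v_{k,t}.
\end{equation}

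\subsection{Connection to earlier methods}

Lemma~\ref{lem:cond} is the conditioning technique introduced by Bolthausen \cite{Bolthausen} for Gaussian matrices. Its version for Haar matrices is used in the analysis of message passing algorithms \cite{RSF,Takeuchi}. There it gives a law of large numbers for an iteration started independently of the matrix. In our problem such a start is already in equipartition within each band, since the eigenvectors of $U_k$ are uniformly distributed. The states of interest are correlated with $U$, and under $\PP$ they are large deviations. We therefore need estimates on the exponential scale. Large deviations averaged over a frozen disorder were used by Ben Arous and Guionnet \cite{BG} for Langevin dynamics, and the form of our conclusion is that of the superexponential estimates of \cite{KOV} for stochastic particle systems.

For $\veps=0$, the representation \eqref{eq:rep} reduces to the Hessenberg form of a Haar matrix \cite{KN}. In that case $v_{k,t}$ is the linear prediction error for the spectral measure with moments \eqref{eq:modes}. If this measure has a limiting density $\rho$ as $N\to\infty$, then by Szeg\H{o}'s theorem \cite{Simon} the limiting value of $\log v_{k,t}$ tends to $\int\log\rho\ud\theta/2\pi$ as $t\to\infty$. This is the entropy of wave kinetic theory. The relation between Szeg\H{o}'s theorem and large deviations of Haar matrices is developed in \cite{GNR}. The point of the definition \eqref{eq:h} is that it also makes sense for a nonlinear orbit.

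The use of frozen randomness to obtain irreversible behavior from a reversible dynamics goes back to the ring model of Kac \cite{Kac} and the random coupling model of Kraichnan \cite{Kraichnan}.

\section{Formal derivation of the H-theorem}\label{sec:formal}

The calculation in this section is heuristic and is not used in the proofs. It explains why $h_t$ should increase and what must be assumed about $H$.

Pretend that the entries of $\xi_{k,t}$ are independent standard Gaussians, and that averages over sites equal their expectations. Given the past, $Z^t(j)$ then has density $p_{a_t(j),v_t}$. The space $W_{k,t}$ is known in advance and has small dimension, so it cannot follow the new fluctuations of $Y_k^t$. This suggests
\[
  v_{k,t+1}\ge\frac1N\sum_j\Var Y_k^t(j).
\]
As $f_\veps$ preserves volume, $Y^t(j)$ has the same differential entropy as $Z^t(j)$, namely $m\log(\pi e)+h_t$. Among laws with given variances, the entropy is largest for independent Gaussians. Together with the concavity of the logarithm, this gives
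\[
  h_{t+1}\ge\frac1N\sum_j\sum_k\log\Var Y^t_k(j)\ge h_t .
\]

Equality requires that $p_{a,v}=p_{b,u}\circ f_\veps$ for some $(b,u)$, where $a=a_t(j)$ and $v=v_t$. Take logarithms and insert \eqref{eq:taylor}. The terms of degree one and two give $(b,u)=(a,v)$. Those of degree three and four give
\[
  \re\sum_k\frac{\bar a_k}{v_k}X_k(z)\equiv0,\qquad\re\sum_k\frac{\bar z_k}{v_k}X_k(z)\equiv0 .
\]
The first identity says that $H$ is constant in the direction $(ia_k/v_k)_k$, which forces $a=0$ if $H$ is nondegenerate. The second says that $1/v\in\cI$. Thus the entropy stops increasing only when the predictable part vanishes and the variances are those of a Rayleigh--Jeans state. The mismatch between the two logarithms is of order $\veps$, so we expect a gain of order $\veps^2$ per step otherwise.

For initial data out of equilibrium the vectors $\xi_{k,t}$ are not all typical, and $h_t$ can decrease. The rigorous statement, Proposition~\ref{prop:H}, bounds the probability of such decreases.

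\section{Convergence to equilibrium}\label{sec:main}

\subsection{Assumption and main theorem}

The only condition on the interaction is the one found above.

\begin{hyp}\label{hyp:A}
There is no $y\in\C^m\setminus\{0\}$ such that $H(z+ty)=H(z)$ for all $z\in\C^m$ and $t\in\R$.
\end{hyp}

Taking $z=0$, we see that the assumption holds whenever $H$ vanishes only at the origin.

\begin{theorem}\label{thm:main}
Let $H$ satisfy Assumption~\ref{hyp:A}, and let $K\ge1$ and $l_0\ge1$. There are constants $C$ and $N_0$, depending only on $H$, $K$ and $l_0$, with the following property. Let $N\ge N_0$ and $0<\veps\le1$, and let $\varphi$ be $1$-Lipschitz. Then, with probability at least $1-e^{-N}$ over $U$, there is a set $\cB\subset(\C^N)^m$ with $\gamma(\cB)\le e^{-KN}$ such that
\begin{equation}\label{eq:main}
  \frac1T\sum_{t=1}^TD(\Phi^tZ)^2\le\frac C{\veps^2}\biggl(\frac1T+\sqrt{\frac{\log N}N}\biggr)
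  \qquad\text{for all }Z\notin\cB\text{ and all }T\ge1 .
\end{equation}
\end{theorem}

Since $K$ is arbitrary, the theorem applies to initial laws far from equilibrium, and to invariant sets of exponentially small measure. Let $\Ent(\mu\,|\,\gamma)$ denote the relative entropy.

\begin{corollary}\label{cor:main}
For every $U$ in the event of Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}
\item[(a)] Let $\mu$ be any probability measure, possibly depending on $U$, with $\Ent(\mu\,|\,\gamma)\le K_0N$. Then with $\mu$-probability at least $1-(K_0+1)/K$, the inequality in \eqref{eq:main} holds for all $T\ge1$.
\item[(b)] Let $A$ be any $\Phi$-invariant Borel set with $\gamma(A)\ge e^{-(K-1)N}$. Then
\[
  \frac1{\gamma(A)}\int_A\min(D^2,1)\ud\gamma\le\frac C{\veps^2}\sqrt{\frac{\log N}N}+e^{-N}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from the entropy inequality
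\begin{equation}\label{eq:entineq}
  \mu(E)\log\frac1{\gamma(E)}\le\Ent(\mu\,|\,\gamma)+\log2 ,
\end{equation}
valid for every Borel set $E$. In (b), by invariance we may replace the integrand by its average over $T$ steps. We bound this average by \eqref{eq:main} on $A\setminus\cB$ and by $1$ on $\cB$, and let $T\to\infty$.
\end{proof}

Part (a) covers Gaussian data with any profile of mode intensities that is bounded above and below. For instance, most of the intensity may be placed in a narrow part of the spectrum, over a small uniform background. It also covers every law obtained from such data by conditioning on an event of probability $e^{-O(N)}$, whatever correlations between phases this creates. Part (b) shows that invariant tori and stable islands which stay out of equilibrium have total measure smaller than $e^{-KN}$ for every $K$, once $N$ is large.

Some average over time is necessary in \eqref{eq:main}. Indeed, since $\gamma$ is invariant, the data which are out of equilibrium at any one prescribed time have the same measure as those which are out of equilibrium at time $0$. The constants are uniform in $\veps$, so the theorem gives thermalization whenever $\veps\gg(\log N/N)^{1/4}$. We do not claim that this threshold is optimal, and we do not track the dependence of $C$ on $K$.

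\subsection{Examples of interactions}\mbox{}

\smallskip
\noindent\textbf{Example 1. Kerr nonlinearity.} For $m=1$ and $H(z)=\frac12\abs z^4$ we have $f_\veps(z)=e^{-i\veps\abs z^2}z$, and $\Phi$ is the map \eqref{eq:kerr}. It is a lossless multimode version of Ikeda's map \cite{Ikeda} for light in a ring cavity. Here $\cI=\R$ and $s(Z)=\norm Z^2$, so the theorem gives equipartition over the whole spectrum of $U$.

\smallskip
\noindent\textbf{Example 2. Resonant four-wave mixing.} Label the bands by the points $k$ of a finite subset of $\mathbb Z^d$, and let
\[
  H(z)=\frac12\sum\bar z_{k_1}\bar z_{k_2}z_{k_3}z_{k_4},
\]
where the sum is over the quadruples with $k_1+k_2=k_3+k_4$ and $\abs{k_1}^2+\abs{k_2}^2=\abs{k_3}^2+\abs{k_4}^2$. This is the resonant part of a truncated cubic Schr\"odinger equation. It is half the average over $(x,t)$ of $\abs{\sum_kz_ke^{i(k\cdot x-\abs k^2t)}}^4$. Hence $H(z)\ge\frac12\abs z^4$, and Assumption~\ref{hyp:A} holds. The space $\cI$ consists of the $\lambda$ with $\lambda_{k_1}+\lambda_{k_2}=\lambda_{k_3}+\lambda_{k_4}$ on all these quadruples. It contains the functions $1$, $k$ and $\abs k^2$, so $\Phi$ conserves mass, momentum and kinetic energy. When they span $\cI$, the equilibrium is the classical Rayleigh--Jeans law
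\[
  s_k=\frac1{\lambda_0+\lambda_1\cdot k+\lambda_2\abs k^2}.
\]

\smallskip
\noindent\textbf{Example 3. A band without interaction.} For $m=2$ and $H(z)=\frac12\abs{z_1}^4$, Assumption~\ref{hyp:A} fails. The second band evolves linearly and keeps all its mode intensities, so the conclusion of the theorem fails too.

\section{An explicitly solvable example}\label{sec:kinetic}

In this section we follow the relaxation in Example~1 for Gaussian data. Let $p$ be a polynomial with no zeros on the unit circle, normalized so that $\rho_0(\theta)=\abs{p(e^{i\theta})}^2$ has mean $1$. We take
\[
  Z^0=p(U)\zeta,
\]
where $\zeta$ has law $\gamma$ and is independent of $U$. Given $U$, the mode with eigenvalue $e^{i\theta}$ has mean intensity $\rho_0(\theta)$. The relative entropy of $Z^0$ is then at most $K_0N$, with $K_0=\max(\rho_0-1-\log\rho_0)$.

The wave kinetic equation for this system is
\begin{equation}\label{eq:wke}
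  \partial_\tau\rho=2\iint\rho\rho_1\rho_2\rho_3\Bigl(\frac1\rho+\frac1{\rho_1}-\frac1{\rho_2}-\frac1{\rho_3}\Bigr)\frac{\mathrm d\theta_1\ud\theta_2}{(2\pi)^2},\qquad\rho(0,\cdot)=\rho_0,
\end{equation}
where $\rho=\rho(\tau,\theta)$, $\rho_i=\rho(\tau,\theta_i)$ for $i=1,2,3$, and $\theta_3=\theta+\theta_1-\theta_2$. In terms of $\hat\rho_l=\int e^{il\theta}\rho\ud\theta/2\pi$ it reads $\partial_\tau\hat\rho_l=-2(1-\abs{\hat\rho_l}^2)\hat\rho_l$. Hence $\hat\rho_l(\tau)=S_\tau(\hat\rho_l(0))$, where
\[
  S_\tau(a)=\frac a{\sqrt{\abs a^2+(1-\abs a^2)e^{4\tau}}}.
\]

\begin{proposition}\label{prop:kinetic}
For each $l\ge1$ there is a constant $C$, depending only on $p$ and $l$, such that for all $0<\veps\le1$ and all integers $t\ge0$,
\[
  \lim_{N\to\infty}\PP\Bigl(\bigl\lvert\ip{Z^t}{U^lZ^t}-\hat\rho_l(\veps^2t)\bigr\rvert>C\veps\Bigr)=0 .
\]
\end{proposition}

The proof uses a closed recursion for the overlap of two states, as in the mean field theory of random neural networks \cite{MSS}.

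\begin{proof}
We write $o(1)$ for terms that tend to zero in probability as $N\to\infty$, with $t$ and $\veps$ fixed. The eigenvalues of $U$ equidistribute, so $\norm{Z^0}=1+o(1)$ and $\ip{Z^0}{U^lZ^0}=\hat\rho_l(0)+o(1)$. By enlarging $C$ we may assume that $\veps$ is small.

Apply Lemma~\ref{lem:cond} with seed $\zeta$ and inputs $\zeta,U\zeta,\dots,U^{\deg p-1}\zeta$, followed by $F(Z^0),\dots,F(Z^{t+l})$. Then $Z^0,\dots,Z^{t+l+1}$ are linear combinations of $\zeta$ and of a uniform frame of fixed size independent of $\zeta$. Such a frame can be realized by orthonormalizing independent vectors with law $\gamma$. The $Z^r$ are thus linear combinations of a fixed number of independent Gaussian vectors, whose Gram matrix tends to the identity. The coefficients are bounded in probability because $\norm{Z^r}=\norm{Z^0}$. The law of large numbers holds uniformly over compact sets of coefficients. Hence, for every continuous $\psi$ of polynomial growth,
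\begin{equation}\label{eq:lln}
  \frac1N\sum_j\psi\bigl(Z^r(j),Z^{r'}(j)\bigr)=\EE\,\psi(x,y)+o(1),
\end{equation}
where $(x,y)$ is a centered complex Gaussian pair whose covariance is the Gram matrix of $(Z^r,Z^{r'})$.

Let such a pair have covariance matrix $\Sigma$, with unit variances and $\EE\,\bar xy=a$. With $\Delta=\operatorname{diag}(-i\veps,i\veps)$, a Gaussian integral gives
\[
  \EE\bigl[\overline{f_\veps(x)}f_\veps(y)\bigr]=\frac a{\det(1+\Sigma\Delta)^2}=\frac a{\bigl(1+\veps^2(1-\abs a^2)\bigr)^2}=:\Psi(a).
\]
Put $A_r=\ip{Z^r}{Z^{r+l}}$. Since $U$ is unitary, $A_{r+1}=\ip{F(Z^r)}{F(Z^{r+l})}=\Psi(A_r)+o(1)$. Therefore $A_t=\Psi^t(A_0)+o(1)$.

By \eqref{eq:lln}, $\norm{F(Z^r)-Z^r}^2\le\veps^2N^{-1}\sum_j\abs{Z^r(j)}^6=6\veps^2+o(1)$. It follows that $\norm{Z^{r+l}-U^lZ^r}\le\sqrt6\,l\veps+o(1)$, and so
\begin{equation}\label{eq:Ar}
  \bigl\lvert A_r-\ip{Z^r}{U^lZ^r}\bigr\rvert\le\sqrt6\,l\veps+o(1),\qquad0\le r\le t .
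\end{equation}
As $\abs{\hat\rho_l(0)}<1$ and $\veps$ is small, with probability tending to one $A_0$ and $\hat\rho_l(0)$ lie in a fixed disc of radius less than $1$ about the origin.

Both $\Psi$ and $S_\tau$ preserve the argument of $a$. The quantity $\log(\abs a^2/(1-\abs a^2))$ changes by $-4\tau$ under $S_\tau$. Under $\Psi$ it changes by $-4\veps^2+O(\veps^4)$, uniformly in $0<\abs a<1$. Hence $\Psi^t(A_0)=S_{\tau'}(A_0)$ with $\tau'=\veps^2t\,(1+O(\veps^2))$. On the fixed disc, $S_\tau$ is Lipschitz uniformly in $\tau\ge0$, and $\abs{\partial_\tau S_\tau}\le Ce^{-2\tau}$. Using \eqref{eq:Ar} with $r=0$, we get $\abs{\Psi^t(A_0)-\hat\rho_l(\veps^2t)}\le C\veps+o(1)$. The claim follows from \eqref{eq:Ar} with $r=t$.
\end{proof}

This shows that the time scale in Theorem~\ref{thm:main} is sharp. Choose $p$ with $\hat\rho_1(0)\ne0$. For small $\veps$, with probability tending to one, $D(Z^t)\ge c$ for all $t\le\veps^{-2}$, where $c>0$ depends only on $p$. For most $U$, the initial states with this property thus have conditional probability at least $\frac12$. By \eqref{eq:entineq}, their Gibbs measure is at least $\frac14e^{-2K_0N}$. So for $K>2K_0$ the factor $\veps^{-2}$ in front of $1/T$ in \eqref{eq:main} cannot be replaced by $o(\veps^{-2})$.

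\section{Proof of convergence}\label{sec:proof}

We return to the setting of \eqref{eq:rep}, where $Z^0$ has law $\gamma$ and is independent of $U$. Throughout this section $N$ is large and
\begin{equation}\label{eq:n}
  n=\Bigl\lfloor\sqrt{N/\log N}\Bigr\rfloor .
\end{equation}
The constants $C,c>0$ may change from line to line, and do not depend on $N$, $\veps$, $t$ or $\varphi$. In \S\ref{sec:prelim} we collect estimates on random frames and on the map $f_\veps$. In \S\ref{sec:Hthm} we prove the H-theorem and use it to control the first $n$ steps of the orbit. In \S\ref{sec:dist} we estimate $D$ and pass to arbitrary times.

\subsection{Preliminaries}\label{sec:prelim}

The first lemma shows that the innovations do not degenerate. It uses the invertibility of the dynamics and the invariance of $\gamma$.

\begin{lemma}\label{lem:lower}
For $0\le t\le N/2$ and $0<\kappa\le1/(2e)$, we have $\PP(v_{k,t+1}\le\kappa)\le(2e\kappa)^{N/2}$.
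\end{lemma}

\begin{proof}
For each fixed $U$, the state $Z^t$ has law $\gamma$. Thus $Z^t$ is independent of $U$, and $Y^t=F(Z^t)$ has law $\gamma$. Run the orbit backward from $Z^t$, using
\[
  Y_k^{r-1}=U_k^{-1}Z_k^r,\qquad Z^{r-1}=F^{-1}(Y^{r-1}),\qquad r=t,\dots,1 .
\]
Apply Lemma~\ref{lem:cond} to the Haar matrices $U_k^{-1}$, with seed $Z^t$. It shows that $Y_k^{t-1},\dots,Y_k^0$ lie in a $t$-dimensional subspace $\widetilde W$ which is independent of $Y^t$. Hence
\[
  N\dist\bigl(Y_k^t,\spn(Y_k^0,\dots,Y_k^{t-1})\bigr)^2\ge N\dist(Y_k^t,\widetilde W)^2,
\]
and the right side is a sum of $d=N-t$ independent exponential variables of mean $1$. In particular it is almost surely positive. By induction on $t$, it follows that $W_{k,t}=\spn(Y_k^0,\dots,Y_k^{t-1})$ almost surely, so the left side equals $Nv_{k,t+1}$. Finally, such a sum is at most $\kappa N$ with probability at most $(\kappa N)^d/d!\le(e\kappa N/d)^d\le(2e\kappa)^{N/2}$.
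\end{proof}

The next lemma prevents the predictable part from concentrating on a few sites.

\begin{lemma}\label{lem:spread}
Let $0<\beta\le\frac14$. With probability at least $1-16^N\beta^{N/4}$, all $x\in V_{k,n}$ and all $S\subset\{1,\dots,N\}$ with $\abs S\ge N/2$ satisfy
\begin{equation}\label{eq:spread}
  \frac1N\sum_{j\in S}\abs{x(j)}^2\ge\beta\norm x^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\abs S<N$. For a fixed $y\in\C^n$ with $\abs y=1$, the vector $x=\sum_ty_t\xi_{k,t}$ is uniform on the unit sphere. The left side of \eqref{eq:spread}, which is $\norm{1_Sx}^2$, is then distributed as the $\abs S$-th smallest of $N-1$ independent uniform variables on $[0,1]$. It is at most $4\beta$ with probability at most $2^N(4\beta)^{N/2}=4^N\beta^{N/2}$.

Since $n\le N/4$, the unit sphere of $\C^n$ has a $\sqrt\beta$-net with at most $(3/\sqrt\beta)^{2n}\le2^N\beta^{-N/4}$ points. Take a union bound over the net and the at most $2^N$ sets $S$. Outside an event of probability $16^N\beta^{N/4}$, every unit vector $x\in V_{k,n}$ satisfies $\norm{1_Sx}\ge2\sqrt\beta-\sqrt\beta$.
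\end{proof}

The conditional law of $\xi_{k,t}$ is singular with respect to Lebesgue measure. It acquires a bounded density when a few coordinates are dropped.

\begin{lemma}\label{lem:density}
Let $N\ge8$, let $E\subset\C^N$ be a subspace of codimension $r\le N-2$, and let $\xi$ be uniform on the unit sphere of $E$. There is a set $J_0$ of $r+1$ indices with the following property. For every proper subset $J\supset J_0$ of $\{1,\dots,N\}$, the vector $(\xi(j))_{j\notin J}$ has a Lebesgue density bounded by $N^{3\abs J}(\pi e)^{-N}$.
\end{lemma}

\begin{proof}
Put $d=N-r$. Write $\xi=By$, where $B$ is an $N\times d$ matrix with $B^*B=1$ and $y$ is uniform on the Euclidean sphere of radius $\sqrt N$ in $\C^d$. By the Cauchy--Binet formula, there is a set $S$ of $d$ rows such that $\det(B_SB_S^*)\ge\binom Nr^{-1}\ge N^{-r}$. Remove one row of $B_S$ to obtain a matrix $B'$, and let $J_0$ be the set of rows of $B$ that are not in $B'$. The rows of $B$ have Euclidean length at most $1$, so $\det(B'B'^*)\ge\det(B_SB_S^*)\ge N^{-r}$.

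The projection of $y$ onto the complex hyperplane $(\ker B')^\perp$ is uniform on a ball of radius $\sqrt N$, whose volume is $(\pi N)^{d-1}/(d-1)!$. On this hyperplane $B'$ has real Jacobian $\det(B'B'^*)$. Using $(d-1)!\le N!\le N^{N+1}e^{-N}$, we see that the density of $B'y=(\xi(j))_{j\notin J_0}$ is at most
\[
  \frac{N^r\,(d-1)!}{(\pi N)^{d-1}}\le N^{2r+2}\pi^{r+1}(\pi e)^{-N}\le N^{3(r+1)}(\pi e)^{-N}.
\]
Each further coordinate that is integrated out ranges over a disc of area $\pi N\le N^3$.
\end{proof}

We now make the equality case of Section~\ref{sec:formal} quantitative. Since $f_\veps$ preserves Lebesgue measure, $p_{b,u}\circ f_\veps$ is a probability density. Its Hellinger affinity with $p_{a,v}$ is
\[
  \cA(a,v;b,u)=\int_{\C^m}\sqrt{p_{a,v}(z)\,p_{b,u}(f_\veps(z))}\ud z\le1 .
\]

\begin{proposition}\label{prop:rigid}
Let $H$ satisfy Assumption~\ref{hyp:A}, and let $0<\kappa<L$. There is $c>0$ such that
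\[
  \cA(a,v;b,u)\le1-c\,\veps^2\bigl(\abs a^2+\dist(1/v,\cI)^2\bigr)
\]
for all $0<\veps\le1$, all $u,v\in[\kappa,L]^m$, and all $a,b\in\C^m$ with $\abs a^2\le2L$.
\end{proposition}

\begin{proof}
Let $B$ be the unit ball of $\C^m$. Let $\cP\subset L^2(B;\R)$ be the finite dimensional space of polynomials
\[
  Q=\alpha+Q_1+Q_2,\qquad Q_1(z)=\re\sum_k\eta_kz_k,\qquad Q_2(z)=\sum_k\lambda_k\abs{z_k}^2,
\]
with $\alpha\in\R$, $\eta\in\C^m$ and $\lambda\in\R^m$. Let $\cP_0$ be the subspace where $\eta=0$ and $\lambda\in\cI$. We first claim that
\begin{equation}\label{eq:alg}
  \norm{Q-Q'\circ f_\veps}_{L^2(B)}\ge c\,\veps\dist(Q,\cP_0)\qquad\text{for all }Q,Q'\in\cP,\ 0<\veps\le1 .
\end{equation}

Let $\Pi$ be the orthogonal projection onto $\cP^\perp$, and let $XQ$ denote the derivative of $Q$ along $X$. For $0\le\veps\le1$ define a linear map on $\cP$ by
\[
  T_\veps Q=\Pi\int_0^1(XQ)\circ f_{-\theta\veps}\ud\theta,\qquad\text{so that}\qquad\veps\,T_\veps Q=-\Pi(Q\circ f_{-\veps}).
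\]
As $f_\veps$ preserves $B$ and Lebesgue measure, the left side of \eqref{eq:alg} equals $\norm{Q\circ f_{-\veps}-Q'}_{L^2(B)}$, which is at least $\veps\norm{T_\veps Q}_{L^2(B)}$. The map $T_\veps$ is continuous in $\veps\in[0,1]$ and vanishes on $\cP_0$. By compactness, it suffices to show that its kernel is exactly $\cP_0$ for each $\veps\in[0,1]$.

Suppose that $T_\veps Q=0$. The polynomials $XQ_1$ and $XQ_2$ are homogeneous of degrees three and four. If $\veps=0$, their sum lies in $\cP$, so both vanish. If $\veps>0$, then $Q\circ f_{-\veps}$ agrees on $B$ with a polynomial of degree at most two, while \eqref{eq:taylor} gives
\[
  Q\circ f_{-\veps}=Q-\veps XQ_1-\veps XQ_2+O(\abs z^5).
\]
Again both vanish. The identity $XQ_2=0$ means that $\lambda\in\cI$. Moreover $2XQ_1$ is the derivative of $H$ in the constant direction $i\bar\eta$, so $\eta=0$ by Assumption~\ref{hyp:A}. This proves \eqref{eq:alg}.

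Write $p=p_{a,v}$ and $q=p_{b,u}\circ f_\veps$. Choose a ball about the origin which has $p$-mass at least $\frac34$ for all admissible $(a,v)$. This ball is invariant under $f_\veps$, so there is $R$ such that its $q$-mass is at most $\frac14$ whenever $\abs b>R$. In that case the total variation distance between $p$ and $q$ is at least $\frac12$, and hence $\cA\le\sqrt3/2$. This implies the assertion, because $\abs a^2+\dist(1/v,\cI)^2$ is bounded.

If $\abs b\le R$, then $p$ and $q$ are bounded below on $B$ by a positive constant. Since $\log p$ and $\log p_{b,u}$ belong to $\cP$, \eqref{eq:alg} gives
\[
  1-\cA=\frac12\int(\sqrt p-\sqrt q)^2\ud z\ge c\int_B(\log p-\log q)^2\ud z\ge c\,\veps^2\dist(\log p,\cP_0)^2 .
\]
The polynomial $\log p$ has coefficients $\eta_k=2\bar a_k/v_k$ and $\lambda=-1/v$. As all norms on $\cP/\cP_0$ are equivalent, $\dist(\log p,\cP_0)^2\ge c\,(\abs a^2+\dist(1/v,\cI)^2)$.
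\end{proof}

\subsection{The H-theorem}\label{sec:Hthm}

Fix $K\ge1$. By Markov's inequality, $\PP(\norm{Z^0}^2>L)\le2^{mN}e^{-LN/2}$. Using this and Lemmas~\ref{lem:lower} and \ref{lem:spread}, we choose $L$, $\kappa$ and $\beta$, depending only on $m$ and $K$, such that each of the following events has probability at most $\frac14e^{-KN}$:
\begin{equation}\label{eq:bad}
  \norm{Z^0}^2>L;\qquad v_{k,t}<\kappa\text{ for some }k\text{ and some }t\le n+1;\qquad\eqref{eq:spread}\text{ fails for some }k,x,S.
\end{equation}
Define the events
\[
  \Omega_t=\bigl\{\norm{Z^0}^2\le L\text{ and }v_{k,r}\ge\kappa\text{ for all }k\text{ and }1\le r\le t\bigr\}\in\cF_{t-1}.
\]
By \eqref{eq:pyth}, on $\Omega_t$ we have $v_t\in[\kappa,L]^m$ and $\norm{a_t}^2\le L$. The entropy production at time $t$ is the $\cF_{t-1}$-measurable quantity
\begin{equation}\label{eq:G}
  G_t=\frac1N\sum_{j=1}^N1_{\{\abs{a_t(j)}^2\le2L\}}\Bigl(\abs{a_t(j)}^2+\dist(1/v_t,\cI)^2\Bigr).
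\end{equation}

\begin{proposition}\label{prop:H}
For $1\le t\le n$,
\[
  \EE\Bigl[1_{\Omega_{t+1}}\exp\Bigl(-\frac N2(h_{t+1}-h_t)\Bigr)\Bigm|\cF_{t-1}\Bigr]\le N^{Cn}\exp\bigl(-c\,\veps^2NG_t\bigr).
\]
\end{proposition}

\begin{proof}
We condition on $\cF_{t-1}$ throughout. We may assume that $\Omega_t$ holds, since $\Omega_{t+1}\subset\Omega_t$. Then $a=a_t$, $v=v_t$ and the spaces $W_{k,t}$ and $V_{k,t-1}$ are fixed. Write $Z=Z^t$ and $Y=Y^t$.

\smallskip
\noindent\emph{Step 1: Discretization.} Consider the set
\[
  \mathcal K=\bigl\{(b,u):\ b_k\in W_{k,t}\text{ for all }k,\ \norm b^2\le L,\ u\in[\kappa,L]^m\bigr\}.
\]
It is a bounded subset of a space of real dimension at most $2mn+m$. It therefore has an $N^{-1}$-net $\mathcal N\subset\mathcal K$ with at most $N^{Cn}$ points. On $\Omega_{t+1}$, the pair given by $b^*_k=P_{W_{k,t}}Y_k$ and $u^*=v_{t+1}$ belongs to $\mathcal K$. By \eqref{eq:av} it satisfies $\sum_k\norm{Y_k-b_k^*}^2/u_k^*=m$. For a nearest point $(b,u)\in\mathcal N$ we have $\abs{h_{t+1}-\sum_k\log u_k}\le C/N$, and the event
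\[
  E_{b,u}=\Bigl\{\sum_k\frac{\norm{Y_k-b_k}^2}{u_k}\le m+\frac CN\Bigr\}
\]
occurs. Hence the conditional expectation in the proposition is at most
\begin{equation}\label{eq:netsum}
  C\sum_{(b,u)\in\mathcal N}\PP(E_{b,u}\mid\cF_{t-1})\prod_k\Bigl(\frac{v_k}{u_k}\Bigr)^{N/2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: A volume estimate.} Fix $(b,u)\in\mathcal N$. Let $J$ be the union of the index sets given by Lemma~\ref{lem:density} for the spaces $V_{k,t-1}^\perp$, so that $\abs J\le mn$. By \eqref{eq:rep} and Lemma~\ref{lem:cond}, the vector $(Z(j))_{j\notin J}$ has a conditional density bounded by
\begin{equation}\label{eq:dens}
  \prod_kN^{3\abs J}(\pi e)^{-N}v_k^{-(N-\abs J)}\le N^{Cn}e^{-mN}\prod_k(\pi v_k)^{-N}.
\end{equation}
Define nonnegative functions on $\C^m$ by
\[
  R_j(z)=\frac12\sum_k\biggl(\frac{\abs{z_k-a_k(j)}^2}{v_k}+\frac{\abs{f_\veps(z)_k-b_k(j)}^2}{u_k}\biggr).
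\]
By \eqref{eq:rep}, we always have $\sum_k\norm{Z_k-a_k}^2/v_k=m$. Thus on $E_{b,u}$,
\[
  \sum_{j\notin J}R_j(Z(j))\le\sum_{j=1}^NR_j(Z(j))\le mN+C .
\]
In other words, the indicator of $E_{b,u}$ is at most $\exp\bigl(mN+C-\sum_{j\notin J}R_j(Z(j))\bigr)$. We integrate this against \eqref{eq:dens}, using
\[
  \int_{\C^m}e^{-R_j(z)}\ud z=\cA_j\prod_k\pi\sqrt{v_ku_k},\qquad\cA_j=\cA\bigl(a(j),v;b(j),u\bigr).
\]
Since $u,v\in[\kappa,L]^m$ and $\abs J\le mn$, the result is
\begin{equation}\label{eq:Ebu}
  \PP(E_{b,u}\mid\cF_{t-1})\le N^{Cn}\prod_k\Bigl(\frac{u_k}{v_k}\Bigr)^{N/2}\prod_{j\notin J}\cA_j .
\end{equation}

\smallskip
\noindent\emph{Step 3: The gain from the nonlinearity.} Let $g_j$ be the $j$-th summand in \eqref{eq:G}, so that $\sum_jg_j=NG_t$ and $0\le g_j\le C$. By Proposition~\ref{prop:rigid} and the bound $\cA_j\le1$, we have $\cA_j\le\exp(-c\veps^2g_j)$ for every $j$. Therefore
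\[
  \prod_{j\notin J}\cA_j\le e^{Cn}\exp(-c\,\veps^2NG_t).
\]
Insert this and \eqref{eq:Ebu} into \eqref{eq:netsum}. The powers of $u_k/v_k$ cancel, and the proposition follows.
\end{proof}

We deduce that the orbit stays close to a sequence of mutually orthogonal states with the Rayleigh--Jeans intensities. Put $s=s(Z^0)$ and
\[
  \Xi^t=\bigl(\sqrt{s_1}\,\xi_{1,t},\dots,\sqrt{s_m}\,\xi_{m,t}\bigr).
\]

\begin{theorem}\label{thm:frame}
With probability at least $1-e^{-KN}$, we have $\norm{Z^0}^2\le L$ and
\[
  \sum_{t=1}^n\norm{Z^t-\Xi^t}^2\le\frac C{\veps^2}.
\]
\end{theorem}

\begin{proof}
The variables
\[
  \mathcal M_t=1_{\Omega_{t+1}}\exp\Bigl(-\frac N2(h_{t+1}-h_1)+c\,\veps^2N\sum_{r=1}^tG_r\Bigr),\qquad0\le t\le n,
\]
are $\cF_t$-measurable. By Proposition~\ref{prop:H}, they satisfy $\EE[\mathcal M_t\mid\cF_{t-1}]\le N^{Cn}\mathcal M_{t-1}$. Hence $\EE\mathcal M_n\le N^{Cn^2}\le e^{CN}$, by \eqref{eq:n}. On $\Omega_{n+1}$ we have $h_{n+1}-h_1\le m\log(L/\kappa)$. So for a sufficiently large constant $C_1$, Markov's inequality gives
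\[
  \PP\Bigl(\Omega_{n+1}\cap\Bigl\{\veps^2\sum_{t=1}^nG_t>C_1\Bigr\}\Bigr)\le\tfrac14e^{-KN}.
\]
From now on we exclude this event and the three events in \eqref{eq:bad}.

Since $\norm{a_t}^2\le L$, at least $N/2$ sites satisfy $\abs{a_t(j)}^2\le2L$. Applying \eqref{eq:spread} to $a_{k,t}\in V_{k,n}$ on this set of sites, we get $G_t\ge\beta\norm{a_t}^2+\frac12\dist(1/v_t,\cI)^2$. Therefore
\begin{equation}\label{eq:sumav}
  \sum_{t=1}^n\Bigl(\norm{a_t}^2+\dist(1/v_t,\cI)^2\Bigr)\le\frac C{\veps^2}.
\end{equation}

It remains to compare $v_t$ with $s$. Fix $t$ and put $x_k=\norm{Z^t_k}^2=v_{k,t}+\norm{a_{k,t}}^2\in[\kappa,L]$. Since $s=s(Z^t)$, \eqref{eq:s} gives $x-s\perp\cI$ and $1/s\in\cI$, and also $s_k\le L$. Thus for every $\lambda\in\cI$,
\[
  \frac{\abs{x-s}^2}{L^2}\le\sum_k(x_k-s_k)\Bigl(\frac1{s_k}-\frac1{x_k}\Bigr)=\sum_k(x_k-s_k)\Bigl(\lambda_k-\frac1{x_k}\Bigr).
\]
It follows that
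\[
  \abs{x-s}\le L^2\dist(1/x,\cI)\le L^2\bigl(\dist(1/v_t,\cI)+\kappa^{-2}\norm{a_t}^2\bigr).
\]
As $\abs{x-v_t}\le\norm{a_t}^2\le L$, we obtain from \eqref{eq:rep} that
\[
  \norm{Z^t-\Xi^t}^2=\norm{a_t}^2+\sum_k\bigl(\sqrt{v_{k,t}}-\sqrt{s_k}\bigr)^2
  \le\norm{a_t}^2+\frac{\abs{v_t-s}^2}\kappa\le C\Bigl(\norm{a_t}^2+\dist(1/v_t,\cI)^2\Bigr).
\]
The theorem now follows from \eqref{eq:sumav}.
\end{proof}

\subsection{The distance from equilibrium}\label{sec:dist}

We next show that the states $\Xi^t$ are in equilibrium. This needs an argument, because they are correlated with $U$. We use two standard concentration inequalities, valid for $r>0$. If $\psi$ is $\ell$-Lipschitz on $((\C^N)^m,\norm\cdot)$, then
\begin{equation}\label{eq:concG}
  \gamma\Bigl(\psi\ge\int\psi\ud\gamma+r\Bigr)\le e^{-Nr^2/\ell^2}.
\end{equation}
If $\widetilde U$ is a Haar unitary of size $d$, and $\psi$ is $\ell$-Lipschitz for the Hilbert--Schmidt norm $\norm A_{\HS}^2=\operatorname{tr}A^*A$, then \cite[Theorem 5.17]{Meckes}
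\begin{equation}\label{eq:concU}
  \PP\bigl(\psi(\widetilde U)\ge\EE\psi(\widetilde U)+r\bigr)\le e^{-(d-2)r^2/(24\ell^2)}.
\end{equation}

\begin{proposition}\label{prop:frame}
For a sufficiently large constant $C$,
\[
  \PP\Bigl(\norm{Z^0}^2\le L\text{ and }\sum_{t=1}^nD(\Xi^t)^2>C\Bigr)\le e^{-KN}.
\]
\end{proposition}

\begin{proof}
We condition on $Z^0$ with $\norm{Z^0}^2\le L$. By \eqref{eq:s} we have $s(\Xi^t)=s$, so the terms with $l=0$ in $D(\Xi^t)$ vanish.

\smallskip
\noindent\emph{Step 1: Site averages and overlaps with earlier inputs.} Define
\[
  \Lambda_t=\biggl\lvert\frac1N\sum_j\varphi(\Xi^t(j))-\int\varphi\,p_{0,s}\ud z\biggr\rvert+\sum_k\norm{P_{W_{k,t}}\xi_{k,t}}.
\]
Given $\cF_{t-1}$, we may realize $\xi_{k,t}$ as $g_k'/\norm{g_k'}$, where $g=(g_k)$ has law $\gamma$ and $g_k'$ is the projection of $g_k$ onto $V_{k,t-1}^\perp$. Then
\[
  \norm{\xi_{k,t}-g_k}\le\delta_k(g):=\norm{g_k-g_k'}+\bigl\lvert\norm{g_k'}-1\bigr\rvert .
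\]
Consequently $\Lambda_t\le\widetilde\Lambda(g)$, where
\[
  \widetilde\Lambda(g)=\biggl\lvert\frac1N\sum_j\varphi\bigl((\sqrt{s_k}\,g_k(j))_k\bigr)-\int\varphi\,p_{0,s}\ud z\biggr\rvert+\sum_k\norm{P_{W_{k,t}}g_k}+(1+\sqrt L)\sum_k\delta_k(g).
\]
This function is $C$-Lipschitz. Its mean square is at most $Cn/N$, because the first term is a centered average of independent variables and $W_{k,t}$ and $V_{k,t-1}$ have dimension at most $n$. By \eqref{eq:concG}, $\EE[\exp(cN\Lambda_t^2)\mid\cF_{t-1}]\le e^{Cn}$. Iterating over $t$ and using $n^2\le N$, we conclude that
\begin{equation}\label{eq:Lambda}
  \sum_{t=1}^n\Lambda_t^2\le C
\end{equation}
outside an event of probability $\frac12e^{-KN}$. This bounds the contribution of the last term of \eqref{eq:D}.

\smallskip
\noindent\emph{Step 2: The revealed part of the matrix.} Fix $k$ and $1\le l\le l_0$, and drop the index $k$. Write $U=U^\circ+\widetilde U$, where
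\[
  U^\circ x=UP_{W_n}x=\sum_{r=1}^n\ip{w_{r-1}}x\,\xi_r .
\]
Let $M$ be the $n\times n$ matrix with entries $M_{rt}=\ip{\xi_r}{U^\circ\xi_t}=\ip{w_{r-1}}{\xi_t}$. It is a contraction, and $\ip{\xi_t}{(U^\circ)^l\xi_t}=(M^l)_{tt}$ because $U^\circ$ has range $V_n$. Let $M^+$ be the part of $M$ with $r\le t$. When \eqref{eq:Lambda} holds,
\[
  \norm{M^+}_{\HS}^2=\sum_{t=1}^n\norm{P_{W_t}\xi_t}^2\le C .
\]
The matrix $M-M^+$ is strictly lower triangular, so its powers have zero diagonal. Hence
\begin{equation}\label{eq:revealed}
  \Bigl(\sum_{t=1}^n\abs{\ip{\xi_t}{(U^\circ)^l\xi_t}}^2\Bigr)^{1/2}\le\norm{M^l-(M-M^+)^l}_{\HS}\le l\bigl(1+\norm{M^+}_{\HS}\bigr)^{l}\le C .
\end{equation}

\smallskip
\noindent\emph{Step 3: The remaining part of the matrix.} Given $\cF_n$, the operator $U^\circ$ and the vectors $\xi_t$ are fixed. By Lemma~\ref{lem:cond}, $\widetilde U$ is a Haar isometry from $W_n^\perp$ to $V_n^\perp$. For $y\in\C^n$ with $\abs y=1$, let
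\[
  \psi_y(\widetilde U)=\re\sum_{t=1}^n\bar y_t\,\bigl\langle\xi_t,\bigl(U^l-(U^\circ)^l\bigr)\xi_t\bigr\rangle .
\]
Since the $\xi_t$ are orthonormal, $\psi_y$ is $l$-Lipschitz for the Hilbert--Schmidt norm. Its mean is zero, because $e^{i\theta}\widetilde U$ has the same law as $\widetilde U$ and the average of $(U^\circ+e^{i\theta}\widetilde U)^l$ over $\theta$ is $(U^\circ)^l$. Apply \eqref{eq:concU} with $d=N-n$ to all $y$ in a $\frac12$-net of the unit sphere of $\C^n$ with at most $5^{2n}$ points. This gives
\[
  \sum_{t=1}^n\bigl\lvert\bigl\langle\xi_t,\bigl(U^l-(U^\circ)^l\bigr)\xi_t\bigr\rangle\bigr\rvert^2\le C
\]
outside an event of probability $e^{-KN}/(2ml_0)$. Together with \eqref{eq:revealed} and $s_k\le L$, this bounds $\sum_t\abs{\ip{\Xi^t_k}{U_k^l\Xi_k^t}}^2$. A union bound over $k$ and $l$ completes the proof.
\end{proof}

To pass from $n$ steps to arbitrary times, we use the maximal ergodic inequality. It states that if a map $\Theta$ preserves $\gamma$, then for every Borel set $E$ and every $\delta>0$,
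\begin{equation}\label{eq:maximal}
  \gamma\Bigl(\sup_{q\ge1}\frac1q\sum_{i=0}^{q-1}1_E\circ\Theta^i>\delta\Bigr)\le\frac{\gamma(E)}\delta .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:frame} and Proposition~\ref{prop:frame} with $K+3$ in place of $K$. The states $Z^t$ and $\Xi^t$ have the same norm and the same value of $s$. So when $\norm{Z^0}^2\le L$, the definition \eqref{eq:D} gives
\[
  D(Z^t)\le D(\Xi^t)+C\norm{Z^t-\Xi^t}.
\]
Hence there is a constant $C_2$ such that the set
\[
  \cB_0=\Bigl\{Z:\ \norm Z^2>L\ \text{ or }\ \sum_{t=1}^nD(\Phi^tZ)^2>\frac{C_2}{\veps^2}\Bigr\},
\]
which depends on $U$, satisfies $\EE\,\gamma(\cB_0)\le2e^{-(K+3)N}\le e^{-(K+2)N}$. By Markov's inequality, $\gamma(\cB_0)\le e^{-(K+1)N}$ with probability at least $1-e^{-N}$. Fix such a $U$ and let
\[
  \cB=\Bigl\{Z:\ \sup_{q\ge1}\frac1q\sum_{i=0}^{q-1}1_{\cB_0}(\Phi^{in}Z)>\frac1n\Bigr\}\supset\cB_0 .
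\]
We add to $\cB$ the null set of points whose orbit has a vanishing band at some time. By \eqref{eq:maximal}, $\gamma(\cB)\le n\gamma(\cB_0)\le e^{-KN}$.

Let $Z\notin\cB$. Then $\norm Z^2\le L$, so $D\le C$ along the whole orbit. Given $T\ge1$, put $q=\lceil T/n\rceil$ and divide the times $1,\dots,qn$ into $q$ blocks of length $n$. At most $q/n$ of the points $Z,\Phi^nZ,\dots,\Phi^{(q-1)n}Z$ lie in $\cB_0$. The block following such a point contributes at most $Cn$ to $\sum_tD(\Phi^tZ)^2$, and every other block contributes at most $C_2/\veps^2$. Therefore
\[
  \sum_{t=1}^TD(\Phi^tZ)^2\le\frac{C_2\,q}{\veps^2}+Cq\le\frac C{\veps^2}\Bigl(1+\frac Tn\Bigr).
\]
Dividing by $T$ and recalling \eqref{eq:n}, we obtain \eqref{eq:main}.
\end{proof}

\end{document}
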